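\documentclass[11pt,a4paper]{article}

\usepackage[centertags,leqno]{amsmath}
\usepackage{amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Def}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\II}{I\!I}
\newcommand{\III}{I\!I\!I}
\newcommand{\Defo}{\operatorname{Def}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\sgr}{\operatorname{sgr}}
\newcommand{\conf}{\operatorname{conf}}
\newcommand{\Area}{\operatorname{Area}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
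\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Monotone Lagrangians on surface group representations and the Weyl problem for hyperbolic ends}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S$ be a closed surface of genus at least two. We prove that for every smooth metric on $S$ of curvature greater than $-1$ and every conformal structure on $S$, there is exactly one hyperbolic end which has this conformal structure at infinity and contains a convex surface with this induced metric. We also prove the dual statement for the third fundamental form. In particular, smooth grafting is a homeomorphism in each of its variables. The deformations preserving the metric form a Lagrangian subspace of the tangent space to the variety of characters. We show that this subspace turns monotonically when the surface is pushed outwards, so that a vanishing theorem for negatively curved surfaces extends to all convex surfaces.

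\medskip
\noindent \emph{AMS classification:} 57M50, 53C42, 30F60, 53D12
\end{abstract}

\section{Introduction}

The Weyl problem asks whether a positively curved metric on the sphere is induced on the boundary of a unique convex body. Its classical solution extends to hyperbolic space \cite{Pog}, where there is also a dual problem, in which the third fundamental form is prescribed \cite{HR,Sc96}. Both problems have been solved for compact hyperbolic $3$-manifolds with smooth strictly convex boundary \cite{La92b,Sc06}. Very recently, Dular and Schlenker settled the case of convex cores \cite{DS}, and Prosanov, Schlenker and Smith studied the anti-de Sitter analogue \cite{PSS}. In these works the $3$-manifold lies on the convex side of the surface. A locally convex surface need not bound anything on that side. On the other side, however, it always bounds a hyperbolic end, and this leads to a different boundary value problem.

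\medskip

In what follows $S$ is a closed oriented surface of genus $g\geq 2$, and $\T$ is its Teichm\"uller space. A \emph{convex surface} $\Sigma$ is a smooth immersion $f:\tilde S\to\H^3$, equivariant under some representation $\pi_1S\to\operatorname{PSL}_2(\C)$, whose shape operator $B=\nabla N$ is positive definite; here $N$ is the oriented unit normal. Up to isometries of $\H^3$, it is the same as a metric $I$ on $S$ and a positive self-adjoint field $B$ satisfying the equations of Codazzi and Gauss,
$$d^\nabla B=0,\qquad K=\det B-1 .$$
We write $\II=I(B\cdot,\cdot)$, $\III=I(B\cdot,B\cdot)$ and $H=\tr B$. The Gauss map sends $x\in\tilde S$ to the endpoint of the ray directed by $N(x)$. It is the developing map of a complex projective structure on $S$. The underlying conformal structure is
$$\conf(\Sigma)=\big[\,I\big((1+B)\cdot,(1+B)\cdot\big)\big]\in\T ,$$
and it is the conformal structure at infinity of the hyperbolic end which contains $\Sigma$.

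Given a metric $h$ on $S$, let $\Defo_+(h)$ be the space of convex surfaces with $I=h$, and $\Defo_-(h)$ the space of those with $\III=h$. Put $A=B$ in the first case and $A=B^{-1}$ in the second. Then $\Defo_\pm(h)$ is the space of positive $h$-self-adjoint fields $A$ such that
\begin{equation}\label{eq:GC}
d^{\nabla^h}A=0,\qquad \det A=1\pm K_h .
\end{equation}
The \emph{Weyl problem for hyperbolic ends} asks whether $\conf$ is a bijection from $\Defo_\pm(h)$ to $\T$. It is the equivariant form of the third of the conjectural extensions of the Weyl problem described by Schlenker in \cite{Sc20}.

The closest earlier result concerns metrics of constant curvature. Fix $\kappa\in(0,1)$. By a theorem of Labourie \cite{La92a} and Schoen \cite{Scho}, every pair $(m,m^*)\in\T\times\T$ of hyperbolic metrics determines, up to isotopy, a unique convex surface with $\det B=\kappa$ whose first and third fundamental forms are isotopic to $m/(1-\kappa)$ and $\kappa m^*/(1-\kappa)$. This surface depends continuously on the pair. Its conformal structure at infinity is the \emph{smooth grafting} $\sgr_\kappa(m,m^*)$ of Bonsante, Mondello and Schlenker \cite{BMS1}, who proved the following in \cite{BMS2}:

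\begin{thm}\label{thm:BMS}
For all $m,m^*\in\T$, the maps $\sgr_\kappa(m,\cdot)$ and $\sgr_\kappa(\cdot,m^*)$ from $\T$ to $\T$ are proper and surjective.
\end{thm}

For pleated surfaces, which are the limit case $\kappa=0$, bijectivity is given by the grafting theorems of Scannell and Wolf \cite{SW} and of Dumas and Wolf \cite{DW}. To our knowledge, injectivity was not known for any smooth metric, even one of constant curvature. The problem also has a version for ideal polyhedral surfaces, related to the circle packing conjecture of Kojima, Mizushima and Tan \cite{KMT,SY,LL}. We treat neither that version nor the case of non-compact surfaces.

\medskip

Our purpose is to solve the problem for smooth metrics, with no assumption on the sign of the curvature.

\begin{thm}\label{thm:main}
Let $h$ be a smooth metric on $S$.
\begin{enumerate}
\item If $K_h>-1$, then $\conf:\Defo_+(h)\to\T$ is a diffeomorphism.
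\item If $K_h<1$ and all contractible closed geodesics of $h$ are longer than $2\pi$, then $\conf:\Defo_-(h)\to\T$ is a diffeomorphism.
\end{enumerate}
\end{thm}

\noindent The curvature bounds are forced by \eqref{eq:GC}, and the condition on closed geodesics is the usual one in the dual Weyl problem \cite{HR,Sc96,Sc06}. As a special case, both maps of Theorem \ref{thm:BMS} are homeomorphisms.

\medskip

We share our symplectic viewpoint with the work of Montcouquiol and Weiss on hyperbolic cone-manifolds \cite{MW}. They read geometric deformations in the variety of characters of a surface, equipped with Goldman's complex symplectic form. Rotations and translations appear there as the real and imaginary times of the same twist flows, and local coordinates follow from a vanishing theorem for classes which are purely rotational or purely translational on each link. In section \ref{sec:lag} we set up a similar picture along a convex surface $\Sigma$. The deformations preserving $I$ are purely rotational and form a real Lagrangian subspace $L_\Sigma$. Those preserving $\III$ are purely translational and form $iL_\Sigma$. Those preserving $\conf(\Sigma)$ form a complex Lagrangian subspace $Q$. The local part of both assertions of Theorem \ref{thm:main} is therefore a single statement:

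\medskip
\noindent{\bf Theorem \ref{thm:transverse}.} \emph{For every convex surface $\Sigma$, we have $L_\Sigma\cap Q=\{0\}$.}
\medskip

An integration by parts proves this when $K<0$ (subsection \ref{sec:vanishing}), but one of its terms has the wrong sign where $K>0$. We get around this in section \ref{sec:moving} by moving $\Sigma$ inside its end. The subspace $Q$ stays fixed, while $L_\Sigma$ turns monotonically. Every convex surface lies between two negatively curved ones, and a comparison argument in the spirit of Arnold's symplectic Sturm theory \cite{Arn} concludes. Section \ref{sec:global} contains the a priori estimates and the proof of Theorem \ref{thm:main}. It ends with a rigidity result for pairs of nested surfaces.

\section{Lagrangian subspaces on the variety of characters}\label{sec:lag}

\subsection{Hyperbolic ends}\label{sec:ends}

We first recall some standard facts, see \cite{KP,La92a,Smi}. A complex projective structure on $S$ is the ideal boundary of a unique maximal hyperbolic end $E\simeq S\times(0,\infty)$. Every convex surface $\Sigma$ embeds, as a surface isotopic to a slice, in the end of its projective structure. Conversely, the Gauss map of a strictly convex slice of $E$ induces the projective structure of $E$.

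The surface $\Sigma$ cuts $E$ into a closed \emph{inner part} $E_\Sigma$ and an outer part, which the normal exponential map identifies with $\Sigma\times[0,\infty)$. The parallel surface at distance $s\geq0$ is convex, and its induced metric is the pull-back of $I$ by $\cosh s+B\sinh s$. A direct computation gives
\begin{equation}\label{eq:parallel}
K_s\,dA_s=K\,dA .
\end{equation}
If $d$ denotes the signed distance to $\Sigma$, positive outside, there is $\eta>0$ such that $e^d$ is smooth on $\{d>-\eta\}$, with Hessian bounded below by a positive constant. Hence a geodesic segment with endpoints in $E_\Sigma$ stays in $E_\Sigma$. Moreover, the open outer half-space of any tangent plane of $\tilde\Sigma$ embeds in $\tilde E\setminus\tilde E_\Sigma$.

By a theorem of Labourie \cite{La91}, $E$ is foliated by convex surfaces $\Sigma_\kappa$ with $\det B=\kappa$. They move outwards as $\kappa$ runs through $(0,1)$, and their curvature $\kappa-1$ is negative.

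\begin{lemma}\label{lem:leaf}
Let $\Sigma$ be a convex surface in $E$. If $0<\kappa<\min\det B$, then $\Sigma_\kappa$ lies in the interior of $E_\Sigma$.
\end{lemma}

\begin{proof}
Let $\Sigma_{\kappa'}$ be the innermost leaf which meets $\Sigma$. At a contact point $\Sigma$ touches this leaf from outside, so $B$ is at most the shape operator of the leaf. Thus $\kappa'\geq\min\det B>\kappa$.
\end{proof}

\subsection{The complex symplectic structure}

Let $\E$ be the flat $\mathfrak{sl}_2(\C)$-bundle of infinitesimal isometries of $E$. As in \cite{HK,MW}, we identify it with $TE\otimes\C$. Real vectors are rotations about the base point, imaginary vectors are translations, and the bracket is the complexified cross product. The flat connection is $D_X=\nabla^E_X+iX\times$, and the complex bilinear extension $\la\cdot,\cdot\ra$ of the metric is parallel.

Along a convex surface, let $J=N\times$ be the rotation by $\pi/2$. Let $\nabla$ be the Levi-Civita connection of $I$, extended by $\nabla N=0$. Then
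\begin{equation}\label{eq:D0}
D_X=\nabla_X+(JBX+iX)\times .
\end{equation}
Explicitly, for a complex vector field $Z$ on $S$ and a complex function $\varphi$,
\begin{equation}\label{eq:D}
D_X(Z+\varphi N)=\nabla_XZ+\varphi(B-iJ)X+\big(d\varphi(X)-\la(B-iJ)X,Z\ra\big)N .
\end{equation}

The holonomy map is a local biholomorphism from the space of projective structures to the variety of characters, see \cite{Dum}. The tangent space to either is thus $H^1(S;\E)$, of complex dimension $6g-6$. A first order variation $\beta\times$ of the flat connection corresponds to the class $[\beta]$. Goldman's form \cite{Gol} is
$$\Omega([\beta],[\beta'])=\int_S\la\beta\wedge\beta'\ra ,$$
and we shall use the real symplectic form $\omega=\Im\Omega$.

Let $Q\subset H^1(S;\E)$ be the space of deformations of the projective structure which preserve the conformal structure to first order. It depends only on $E$, and it is a complex subspace of dimension $3g-3$. In a projective coordinate $z$, its elements are represented by the forms $q(z)\,dz\otimes(\zeta-z)^2\partial_\zeta$, where $q\,dz^2$ is a holomorphic quadratic differential. These forms take values in the null line of parabolic fields fixing $z$. In particular, $Q$ is Lagrangian for $\omega$.

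We need to write these forms along $\Sigma$. Let $(e_1,e_2)$ be an oriented orthonormal frame and $n=e_1+ie_2$. The lines $\C n$ and $\C\bar n$ consist of the parabolic fields fixing one end or the other of the normal geodesic. By \eqref{eq:D}, the normal components of $D_Xn$ and $D_X\bar n$ are $-\la(1+B)X,n\ra$ and $\la(1-B)X,\bar n\ra$. The second vanishes on a horosphere, so it is $\C n$ which corresponds to the Gauss map. A closed form with values in $\C n$ must then be of the type $w=q\,\la(1+B)\cdot,n\ra\,n$ for some function $q$. Consequently
\begin{equation}\label{eq:w}
\Im w=T(1+B),\qquad T\text{ self-adjoint and trace-free},
\end{equation}
and $w=0$ as soon as $\Im w=0$.

\subsection{Rotational classes}

\begin{Def}
A $1$-form $b$ on $\Sigma$ is \emph{rotational} if it takes values in the real tangent bundle $TS\subset\E$ and is closed for $D$. We denote by $L_\Sigma\subset H^1(S;\E)$ the real subspace of classes of rotational forms.
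\end{Def}

Such a form is a diffuse version of a bending cocycle. By \eqref{eq:D}, a field of endomorphisms $b$ is rotational if and only if
\begin{equation}\label{eq:rot}
d^\nabla b=0,\qquad \tr b=0,\qquad Bb\text{ is self-adjoint}.
\end{equation}
The last two conditions say that $b$ is trace-free and self-adjoint for $\II$. Hence $\det b<0$ wherever $b\neq0$, a fact which goes back to Blaschke's proof of the rigidity of ovaloids.

The next two statements are an instance of the pseudo-holomorphic methods of Vekua \cite{Vek} and Labourie \cite{La89,La92b}. We include the short proofs.

\begin{lemma}\label{lem:vekua}
Let $I$ be any metric on $S$ and $B$ any positive self-adjoint field. If $Z$ is a real vector field such that $\nabla Z\in\R B+\R J$ at every point, then $Z=0$.
\end{lemma}

\begin{proof}
The hypothesis says that the symmetric part of $\nabla I(Z,\cdot)$ is proportional to $\II$. Put $Y=B^{-1}Z$, so that $I(Z,\cdot)=\II(Y,\cdot)$. Up to terms of order zero, this is the equation $\bar\partial Y=0$ for the conformal structure of $\II$. By the similarity principle \cite{Vek}, a non-zero solution has only isolated zeroes, all of positive index. This is impossible since $\chi(S)<0$.
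\end{proof}

\begin{prop}\label{prop:L}
Let $\Sigma$ be a convex surface.
\begin{enumerate}
\item The map $b\mapsto[b]$ is injective on rotational forms. The subspace $L_\Sigma$ is Lagrangian for $\omega$ and depends smoothly on $\Sigma$.
\item Near $\Sigma$, the spaces $\Defo_+(I)$ and $\Defo_-(\III)$ are manifolds of dimension $6g-6$, which vary smoothly with the prescribed metric. The differential of the holonomy maps their tangent spaces isomorphically onto $L_\Sigma$ and $iL_\Sigma$ respectively.
\end{enumerate}
\end{prop}

\begin{proof}
The two algebraic conditions in \eqref{eq:rot} define a bundle $F$ of rank two, whose annihilator for the pairing $\la\cdot\wedge\cdot\ra$ is $\R B+\R J$. The adjoint of $d^\nabla$ on $F$ is therefore the operator of Lemma \ref{lem:vekua}. It is elliptic and injective, and its real index is $6-6g$ by Riemann--Roch. So $d^\nabla$ is surjective on sections of $F$, and its kernel has dimension $6g-6$ and varies smoothly.

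Suppose that $b=D(Z+\varphi N)$ is rotational, and write $Z=Z_1+iZ_2$, $\varphi=\varphi_1+i\varphi_2$. The imaginary tangential part of \eqref{eq:D} gives $\nabla Z_2=\varphi_1J-\varphi_2B$. Hence $Z_2=0$, and then $\varphi=0$. The normal part now gives $Z_1=0$, so $b=0$. Thus $\dim L_\Sigma=6g-6$. Since $\Omega$ is real on $L_\Sigma$, the first assertion follows.

A variation $\dot B$ is self-adjoint and preserves $\det B$ if and only if $J\dot B$ is a section of $F$. The linearization of \eqref{eq:GC} is thus surjective. This argument uses only the positivity of $A$, so it applies for both signs. The implicit function theorem and elliptic regularity give the manifold structures.

If $I$ is fixed, \eqref{eq:D0} shows that the holonomy varies by the class of the rotational form $J\dot B$. If $\III$ is fixed, we identify $TS\oplus\R$ with $TE|_\Sigma$ by $(Z,\varphi)\mapsto BZ+\varphi N$. In this gauge $\nabla^E$ depends only on $\III$, and $D_X=\nabla^E_X+i(AX)\times$ with $A=B^{-1}$. So the holonomy varies by $i[B\dot A]$, and $B\dot A$ is real, tangent and closed, that is, rotational. In both cases we conclude by injectivity and a dimension count.
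\end{proof}

\subsection{A vanishing theorem}\label{sec:vanishing}

For an endomorphism $P$ of $TS$ we write $\adj P=\tr P-P$. If $P$ is self-adjoint, then $\adj P=-JPJ$ and $PJP=(\det P)J$. The Codazzi equation says that $\adj B$ is divergence-free.

\begin{prop}\label{prop:vanishing}
If $K<0$ everywhere, then $L_\Sigma\cap Q=\{0\}$.
\end{prop}

\begin{proof}
Let $b$ be rotational, let $w$ be as in \eqref{eq:w}, and suppose that
$$w-b=D\big(Z_1+iZ+(\varphi_1+i\varphi_2)N\big),$$
where $Z_1,Z,\varphi_1,\varphi_2$ are real. The normal part of this equation reads
\begin{equation}\label{eq:normal}
\nabla\varphi_1=BZ_1-JZ,\qquad\nabla\varphi_2=BZ+JZ_1 .
\end{equation}
Eliminating $Z_1$, we find
\begin{equation}\label{eq:c}
\nabla\varphi_1+BJ\nabla\varphi_2=K\,JZ .
\end{equation}
The imaginary tangential part reads $\nabla Z+\varphi_2B-\varphi_1J=T(1+B)$. We multiply it on the right by the divergence-free field $M=\adj(1+B)=1+\adj B$. Since $\tr T=\tr JT=0$, taking traces yields
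$$\dv(MZ)=-(H+2\det B)\varphi_2,\qquad\dv(MJZ)=-(2+H)\varphi_1 .$$
Therefore
$$\int_S(2+H)\varphi_1^2+(H+2\det B)\varphi_2^2=\int_S\la MJZ,\nabla\varphi_1\ra+\la MZ,\nabla\varphi_2\ra .$$
We have $-JMJ=1+B$ and $-JMBJ=(1+B)\adj B=M+K$. By \eqref{eq:c}, the integrand on the right is thus $K\la(1+B)Z,Z\ra-\la KZ,\nabla\varphi_2\ra$. Again by \eqref{eq:c}, $KZ=-J\nabla\varphi_1+(\adj B)\nabla\varphi_2$. As $\la J\nabla\varphi_1,\nabla\varphi_2\ra$ integrates to zero, we obtain
$$\int_S(2+H)\varphi_1^2+(H+2\det B)\varphi_2^2+\la(\adj B)\nabla\varphi_2,\nabla\varphi_2\ra-K\la(1+B)Z,Z\ra=0 .$$
All terms are non-negative, so $\varphi_1$, $\varphi_2$ and $Z$ vanish, and so does $Z_1$ by \eqref{eq:normal}. Hence $w=b$ is real, and $w=0$.
\end{proof}

\section{Deformations of a convex surface in its end}\label{sec:moving}

In this section the end $E$ is fixed, and so are the symplectic space $(H^1(S;\E),\omega)$ and its subspace $Q$.

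\subsection{Monotonicity}

A smooth family $\Sigma_t$ of convex surfaces in $E$ is \emph{expanding} if its outward normal speed $\psi$ is non-negative. A smooth path $L_t$ of Lagrangian subspaces is \emph{non-negative} if $\omega(x_t,\dot x_t)\geq0$ for every smooth path $x_t\in L_t$. This quantity is a quadratic form in $x_t$, and the path is \emph{positive} if the form is definite.

\begin{lemma}\label{lem:mono}
Let $\Sigma_t$ be an expanding family. Then the path $L_{\Sigma_t}$ is non-negative, and it is positive if $\psi>0$. Moreover $I$ and $\III$ are each non-decreasing up to isotopy.
\end{lemma}

\begin{proof}
Parametrize the family so that $\partial_tf=\psi N$. Let $b_t$ be a smooth family of rotational forms and $x_t=[b_t]$. Since $D$ is flat, $\dot x_t$ is represented by
$$D_{\partial_t}b_t=\nabla^E_{\partial_t}b_t+i\psi Jb_t .$$
The first term is real, as is $b_t$. Hence
$$\omega(x_t,\dot x_t)=\int_S\psi\,\la b_t\wedge Jb_t\ra=-2\int_S\psi\det b_t\,dA ,$$
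which proves the first assertion.

In this parametrization $\dot I=2\psi\II$. For $\III$, regard $f$ and $N$ as maps to Minkowski space $\R^{3,1}$, so that $\III=\la dN,dN\ra$. We have $\la\dot N,f\ra=-\psi$, so we may reparametrize the family in such a way that $\dot N=\psi f$. Then $\dot\III=2\psi\la df,dN\ra=2\psi\II$.
\end{proof}

\subsection{Interpolating between two surfaces}

\begin{lemma}\label{lem:square}
Let $\Sigma'$ and $\Sigma$ be convex surfaces in $E$, with $\Sigma'$ in the interior of $E_\Sigma$. There is a smooth family of convex surfaces $\Sigma_{s,t}$, for $(s,t)\in[0,s_1]\times[0,t_1]$, which is expanding in each variable and such that:
\begin{enumerate}
\item $\Sigma_{0,t}=\Sigma'$ for all $t$;
\item $\Sigma_{s,t_1}$ is the parallel surface of $\Sigma'$ at distance $s$, for all $s$;
\item $\Sigma_{s_1,0}=\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d'$ and $d$ be the signed distances to $\Sigma'$ and $\Sigma$. Choose $\eta\in(0,1)$ such that $d<-\eta$ on $\Sigma'$ and $e^d$ is smooth and strictly convex on $\{d>-\eta\}$. Choose $s_1$ such that $d'\leq s_1-1$ on $\Sigma$, and $t_1$ such that $d\leq t_1-1$ on $\{0\leq d'\leq s_1\}$.

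Fix $\varepsilon>0$ with $2\varepsilon<1-e^{-\eta}$. Let $\mu(u,v)$ be a regularized maximum: $\mu$ is smooth, convex and non-decreasing in each variable, $\partial_u\mu+\partial_v\mu=1$, $\max\leq\mu\leq\max+\varepsilon$, and $\mu=\max$ when $|u-v|\geq\varepsilon$. On $\{d'\geq0\}$ we set
$$G_{s,t}=\mu\big(e^{d'-s}-1,\;e^{d-t}-1\big),\qquad\Sigma_{s,t}=\{G_{s,t}=0\}.$$
Near a zero of $G_{s,t}$, either the second argument plays no role, or it is at least $-2\varepsilon$ at that zero, and then $d>-\eta$. So $G_{s,t}$ is smooth near its zero set, with positive definite Hessian.

Consider an outward normal ray of $\Sigma'$. The function $G_{s,t}$ is non-positive at its origin and tends to $+\infty$ along it. The function $d'$ has positive derivative along the ray. So does $d$ wherever $d>-\eta$, because it starts below $-\eta$ and $e^d$ is strictly convex above that level. Hence $G_{s,t}$ has exactly one zero on the ray, and this zero is transverse. It follows that $\Sigma_{s,t}$ is a smooth graph over $\Sigma'$, depends smoothly on $(s,t)$, and is a convex surface. The family is expanding since $G_{s,t}$ is non-increasing in $s$ and in $t$.

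Finally, on each surface listed in 1--3, one argument of $\mu$ vanishes and the other is less than $-\varepsilon$. So $G_{s,t}$ vanishes there.
\end{proof}

\subsection{Transversality}

\begin{thm}\label{thm:transverse}
For every convex surface $\Sigma$, we have $L_\Sigma\cap Q=\{0\}$.
\end{thm}

\begin{proof}
Let $r=6g-6$. We identify $H^1(S;\E)$ with $\C^r$ by a real symplectic isomorphism which sends $Q$ to $\R^r$, with the convention $\omega(x,ix)>0$ on $\C^r$. Any Lagrangian subspace is of the form $L=u\R^r$ with $u$ unitary. The unitary matrix $U(L)=uu^{T}$ depends only on $L$, and it has the eigenvalue $1$ if and only if $L\cap Q\neq\{0\}$.

Along a path, write $\dot u=iuP$ with $P$ Hermitian. Then $\Re P$ is the matrix of the form $\omega(x,\dot x)$, and $U^{-1}\dot U=2i\,\bar u\,(\Re P)\,u^T$. So the eigenvalues of $U$ move counterclockwise along a non-negative path.

By Lemma \ref{lem:leaf}, the interior of $E_\Sigma$ contains a convex surface $\Sigma'$ of negative curvature. Let $\Sigma_{s,t}$ be the family given by Lemma \ref{lem:square}. Its parameters range over a rectangle, so the eigenvalues of $U(L_{\Sigma_{s,t}})$ have continuous arguments
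$$\theta_1(s,t)\leq\dots\leq\theta_r(s,t)\leq\theta_1(s,t)+2\pi .$$
By Lemma \ref{lem:mono}, each $\theta_j$ is non-decreasing in $s$ and in $t$.

On the sides $s=0$ and $t=t_1$ of the rectangle, all surfaces are parallel to $\Sigma'$. They have negative curvature by \eqref{eq:parallel}, so $1$ is not an eigenvalue there by Proposition \ref{prop:vanishing}. We may thus choose the $\theta_j$ to lie in $(0,2\pi)$ along these two sides. Then
$$0<\theta_j(0,0)\leq\theta_j(s_1,0)\leq\theta_j(s_1,t_1)<2\pi$$
for all $j$. Since $\Sigma_{s_1,0}=\Sigma$, the theorem follows.
\end{proof}

As $Q$ is a complex subspace, we also have $iL_\Sigma\cap Q=\{0\}$. Together with Proposition \ref{prop:L}, this gives:

\begin{cor}\label{cor:local}
For any smooth path of metrics $h_t$ on $S$, the map $(t,\Sigma)\mapsto(t,\conf(\Sigma))$, defined for $\Sigma\in\Defo_\pm(h_t)$, is a local diffeomorphism.
\end{cor}

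\section{The global shape of the deformation space}\label{sec:global}

\subsection{Surfaces of constant curvature}

\begin{prop}\label{prop:sgr}
Theorem \ref{thm:main} holds if $h$ has constant curvature. Moreover, for every $\kappa\in(0,1)$, the maps
$$(m,m^*)\mapsto\big(m,\sgr_\kappa(m,m^*)\big),\qquad(m,m^*)\mapsto\big(m^*,\sgr_\kappa(m,m^*)\big)$$
are homeomorphisms of $\T\times\T$.
\end{prop}

\begin{proof}
The theorem of Labourie and Schoen identifies $\Defo_+(m/(1-\kappa))$ with $\T$, and $\conf$ with $\sgr_\kappa(m,\cdot)$. This map is a local homeomorphism by Corollary \ref{cor:local}, and it is proper by Theorem \ref{thm:BMS}. It is therefore a covering of $\T$ by $\T$, hence bijective. The same argument applies to $\Defo_-(\kappa m^*/(1-\kappa))$. The two maps in the statement are then continuous bijections, and we conclude by invariance of domain.
\end{proof}

\subsection{Compactness}

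We fix a sign $\pm$, and call a metric \emph{admissible} if it satisfies the corresponding hypothesis of Theorem \ref{thm:main}. The following statement is in the line of the compactness theorems of Labourie \cite{La89} and Schlenker \cite{Sc96,Sc06}. Since our surfaces are only immersed, we give a direct proof.

\begin{prop}\label{prop:compact}
Let $h_k$ be metrics converging smoothly to an admissible metric $h$. Let $\Sigma_k\in\Defo_\pm(h_k)$ be such that $\conf(\Sigma_k)$ converges. Then a subsequence of $\Sigma_k$ converges smoothly to an element of $\Defo_\pm(h)$.
\end{prop}

In the proof we omit the index $k$, and the positive constants $c,C$ do not depend on it. We begin by placing a controlled surface inside $\Sigma$.

By \eqref{eq:GC}, there is a fixed $\kappa\in(0,1)$ with $\kappa<\det B$ for all large $k$. The leaf $\Sigma_\kappa$ of the end of $\Sigma$ lies in the interior of $E_\Sigma$ by Lemma \ref{lem:leaf}. Let $(m,m^*)$ be its parameters, so that $\sgr_\kappa(m,m^*)=\conf(\Sigma)$. By Lemmas \ref{lem:mono} and \ref{lem:square}, the first and third fundamental forms of the leaf are bounded above, up to isotopy, by those of $\Sigma$. So $m$ stays in a compact subset of $\T$ in the case $+$, and $m^*$ does in the case $-$. By Proposition \ref{prop:sgr}, the pair $(m,m^*)$ stays in a compact set.

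We can therefore find a fixed $\delta>0$ such that the inner parallel surface $\Sigma'$ of $\Sigma_\kappa$ at distance $\delta$ is convex, with principal curvatures, area and systole at least $c$. Let $d$ be the distance to $\Sigma'$, and $R=\max_\Sigma d$. Note that $d\geq\delta$ on $\Sigma$ and on all its tangent planes.

\begin{lemma}\label{lem:height}
The numbers $R$ are bounded.
\end{lemma}

\begin{proof}
The nearest point projection to $\Sigma'$ contracts lengths by a factor at least $\cosh d$. In the case $+$, the area and the diameter of $\Sigma$ are bounded. The first bound controls $\min_\Sigma d$, and the second then controls $R$.

In the case $-$, we assume that $R\to\infty$ and find a long thin neck, which is the degeneration familiar from \cite{HR,Sc06}. By Gauss--Bonnet, $\Area(I)=\Area(\III)+2\pi|\chi(S)|\leq C$.

\emph{Finding a neck.} Let $\alpha:[0,R]\to\tilde E$ be a normal segment from $\tilde\Sigma'$ to a point of $\tilde\Sigma$ where $d=R$. Let $\Pi_s$ be the plane orthogonal to $\alpha$ at $\alpha(s)$, and $U_s$ the outer half-space that it bounds. We identify $U_0$ with a half-space of $\H^3\subset\R^{3,1}$, and regard $s$ as a function on it. For $x\in U_s$ we have
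\begin{equation}\label{eq:half}
\sinh d(x)\geq\sinh\operatorname{dist}(x,\Pi_0)\geq\sinh s\,\cosh\operatorname{dist}(x,\alpha(s)).
\end{equation}
Integrating $1/\cosh d$ along rays from $\alpha(s)$, we see that $U_s$ projects to a subset of $\tilde\Sigma'$ of diameter at most $\pi/\sinh s$. So there is a fixed $s_0>0$ such that $U_{s_0}$ embeds in $E$. By \eqref{eq:half}, $\tilde E_\Sigma\cap\overline{U_{s_0}}$ is a compact convex body, and it contains $\alpha([s_0,R])$.

For $s_0<s<R$, the convex curve $\gamma_s=\tilde\Sigma\cap\Pi_s$ bounds the disk $\Delta_s=\tilde\Sigma\cap U_s$. Since $|\nabla s|\leq1$, the coarea formula gives $\int_{s_0}^R\operatorname{length}(\gamma_s)\,ds\leq C$. Fix a small $\varepsilon>0$. If $s\leq R-1$ and some point of $\gamma_s$ is at distance more than $\varepsilon$ from $\alpha(s)$, then by convexity the lengths of the curves $\gamma_{s'}$, $s\leq s'\leq s+\frac12$, are bounded below in terms of $\varepsilon$. Hence, for $R$ large, there is an interval of length $5$ on which every $\gamma_s$ lies within $\varepsilon$ of $\alpha(s)$. We shift the parameter so that this interval is $[-1,4]$, and put $W=\tilde\Sigma\cap\{0\leq s\leq3\}$. Below, $C$ is also independent of $\varepsilon$.

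\emph{A short curve on the neck.} The parallel surface of $W$ at distance $1$ lies on the boundary of a convex body of bounded diameter. Its area is thus bounded, which gives
$$\int_W(H+\det B)\,dA\leq C .$$
Let $y=(y_1,y_2)$ be the component of $f\in\R^{3,1}$ orthogonal to the $2$-plane spanned by $\alpha$. Then $|y|\leq2\varepsilon$ on $W$. A linear function $\ell=\la f,v\ra$ satisfies
\begin{equation}\label{eq:hess+}
\Hess_I\ell=\ell\,I-\la N,v\ra\,\II .
\end{equation}
With $a=|y|^2/2$, it follows that
$$\dv\big((\adj B)\nabla a\big)=\sum_j\la(\adj B)\nabla y_j,\nabla y_j\ra+|y|^2H-2\la N,y\ra\det B .$$
Let $\xi$ be the unit tangent of the curves $\gamma_s$. The metric of $\H^3$ is the orthogonal sum of $(1+|y|^2)ds^2$ and of a metric in $y$ which is at most $|dy|^2$. Since $ds(\xi)=0$, this implies $|dy(X)|^2\geq\la X,\xi\ra^2$ for all $X$ tangent to $W$. So the sum over $j$ above is at least $\la(\adj B)\xi,\xi\ra=\II(J\xi,J\xi)$. Integrating against a fixed cut-off function of $s$, supported in $(0,3)$ and equal to $1$ on $[1,2]$, we get
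$$\int_{\{1\leq s\leq2\}}\II(J\xi,J\xi)\,dA\leq C\varepsilon .$$
Let $k_s$ be the curvature of the plane convex curve $\gamma_s$, so that $\int_{\gamma_s}k_s\leq2\pi+C\varepsilon^2$. We have
$$|B\xi|\leq\II(\xi,\xi)+|\II(\xi,J\xi)|\leq k_s+\big(H\,\II(J\xi,J\xi)\big)^{1/2}.$$
By the coarea formula and Cauchy--Schwarz, there is $s\in[1,2]$ such that
\begin{equation}\label{eq:length}
\operatorname{length}_{\III}(\gamma_s)\leq2\pi+C\sqrt\varepsilon .
\end{equation}

At a point of $\gamma_s$, the tangent plane of $\tilde\Sigma$ passes within $\varepsilon$ of $\alpha(s)$ and has both points $\alpha(s\pm1)$ on its inner side. Hence $|\la N,\alpha'(s)\ra|\leq C\varepsilon$. The geodesic curvature of $\gamma_s$ for $I$ has absolute value $k_s|\la N,\alpha'(s)\ra|$, so Gauss--Bonnet yields
\begin{equation}\label{eq:area}
\Area_{\III}(\Delta_s)=\int_{\Delta_s}\det B\,dA\geq\int_{\Delta_s}K\,dA\geq2\pi-C\varepsilon .
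\end{equation}

\emph{Conclusion.} Since $h$ is admissible, there is $\lambda\in(0,1)$ such that, for large $k$, the metric $h_k$ has curvature at most $\lambda$ and no contractible closed geodesic shorter than $2\pi/\sqrt\lambda$. Then $(\tilde S,h_k)$ is $\operatorname{CAT}(\lambda)$, see \cite[II.4.16]{BH}. By Reshetnyak's theorem \cite{Res}, a closed curve of length $l<2\pi/\sqrt\lambda$ in this space is the boundary value of a $1$-Lipschitz map defined on a convex domain of perimeter $l$ in the sphere of curvature $\lambda$. If the curve is simple, the image of this map covers the disk that it bounds. By the isoperimetric inequality on the sphere, the area of this disk is at most
$$\frac{2\pi}{\lambda}\Big(1-\sqrt{1-\lambda l^2/4\pi^2}\Big).$$
For $l=2\pi$ this equals $2\pi/(1+\sqrt{1-\lambda})<2\pi$. This contradicts \eqref{eq:length} and \eqref{eq:area} when $\varepsilon$ is small.
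\end{proof}

\begin{lemma}\label{lem:barrier}
There is a continuous function $\phi$ on $S$, with $|\phi|\leq C$, having the following property. Near each point $x$ there is a smooth function $\ell\leq\phi$ such that, at $x$,
$$\ell=\phi\qquad\text{and}\qquad\Hess_{h_k}\ell\geq c\,h_k-C\,\II .$$
\end{lemma}

\begin{proof}
In the case $+$, take $\phi=\sinh d$. Let $v$ be the unit normal of $\tilde\Sigma'$ at the projection of $f(x)$, and $\ell=\la f,v\ra$. Then $\ell\leq\phi$ near $x$, with equality at $x$. At this point $\ell\geq\sinh\delta$ and $|\la N,v\ra|\leq\cosh R$, so \eqref{eq:hess+} gives the result.

In the case $-$, let $P_x$ be the tangent plane at $f(x)$. The function $e^d$ is uniformly convex on $P_x$. So $d$ attains its minimum $\tau(x)\in[\delta,R]$ at a unique point $p'\in P_x$, and $\tau$ is continuous. Take $\phi=-\sinh\tau$. Let $p$ be the projection of $p'$ to $\tilde\Sigma'$. It lies on the inner side of $P_x$, because the outer half-space does not meet $\tilde\Sigma'$. The function $\ell=\la N,p\ra$ is minus the hyperbolic sine of the distance from $p$ to the tangent plane. Hence $\ell\leq\phi$ near $x$, with equality at $x$, and
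\begin{equation}\label{eq:hess-}
\Hess_{\III}\ell=-\ell\,\III+\la f,p\ra\,\II .
\end{equation}
At $x$ we have $-\ell\geq\sinh\delta$. Applying \eqref{eq:half} to the segment from $p$ to $p'$, we get $\sinh\tau\,\cosh\operatorname{dist}(f(x),p')\leq\sinh R$. Therefore
$$|\la f(x),p\ra|=\cosh\tau\,\cosh\operatorname{dist}(f(x),p')\leq\coth\delta\,\sinh R .\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:compact}]
We use Pogorelov's method. Let $a_1\geq a_2$ be the eigenvalues of $A$. In both cases $\II=h_k(A\cdot,\cdot)$. Let $x$ be a maximum point of $\log a_1+\Lambda\phi$, where the constant $\Lambda$ will be chosen below. Take an orthonormal frame which diagonalizes $A$ at $x$ and is parallel along the geodesics issuing from $x$. Then $\log A_{11}+\Lambda\ell$ has a local maximum at $x$.

We denote covariant derivatives by indices after a comma. By the Codazzi equation, $A_{ij,l}$ is totally symmetric and $|A_{11,22}-A_{22,11}|\leq Ca_1$. Differentiating $\log\det A=\log(1\pm K_{h_k})$ twice, we obtain at $x$
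$$\sum_i\frac{A_{11,ii}}{a_i}\geq\sum_{i,j}\frac{A_{ij,1}^2}{a_ia_j}-C-C\frac{a_1}{a_2}.$$
It follows that
$$\sum_i\frac{(\log A_{11})_{,ii}}{a_i}=\frac1{a_1}\sum_i\Big(\frac{A_{11,ii}}{a_i}-\frac{A_{i1,1}^2}{a_ia_1}\Big)\geq-\frac{C}{a_2}.$$
By Lemma \ref{lem:barrier}, $\sum_i\ell_{,ii}/a_i\geq c/a_2-C$. At the maximum we thus have $(\Lambda c-C)/a_2\leq\Lambda C$. For a fixed large $\Lambda$ this bounds $a_2(x)$ from below, hence $a_1(x)$ from above. As $\phi$ is bounded, we get $c\leq A\leq C$ on $S$.

The higher estimates are standard. Given $x_0$, put $u=\la f,N(x_0)\ra$ in the case $+$ and $u=\la N,f(x_0)\ra$ in the case $-$. By \eqref{eq:hess+} and \eqref{eq:hess-},
$$\det\big(u\,h_k\mp\Hess u\big)=(1\pm K_{h_k})\big(1+u^2\mp|\nabla u|^2\big).$$
On a ball of fixed radius about $x_0$, the function $u$ is bounded in $C^2$ and this Monge--Amp\`ere equation is uniformly elliptic. The interior estimates of \cite[Chapter 17]{GT} and Schauder theory bound all derivatives of $u$, hence all derivatives of $A$.
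\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $h$ be admissible, and let $m$ be a hyperbolic metric. The metrics $t^2h$, $t\geq1$, are admissible. If $t$ is large enough, so are all the metrics $t^2((1-s)h+sm)$, $0\leq s\leq1$. We thus obtain a smooth path $h_t$, $0\leq t\leq1$, of admissible metrics, which joins $h_0=h$ to a metric $h_1$ of constant curvature.

Consider the map $(t,\Sigma)\mapsto(t,\conf(\Sigma))$ from $\{(t,\Sigma):\Sigma\in\Defo_\pm(h_t)\}$ to $[0,1]\times\T$. It is a local diffeomorphism by Corollary \ref{cor:local}, and it is proper by Proposition \ref{prop:compact}. So it is a finite covering. Its fibres over $t=1$ have exactly one point by Proposition \ref{prop:sgr}. The same is then true over $t=0$.
\end{proof}

\subsection{Nested surfaces}

The monotonicity also allows us to replace the conformal structure at infinity by the metric of a second surface, at least locally.

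\begin{cor}
Let $\Sigma'$ and $\Sigma$ be disjoint convex surfaces in a hyperbolic end. Then $L_{\Sigma'}\cap L_\Sigma=\{0\}$. Hence a first order deformation of the end and of the two surfaces which preserves both induced metrics is trivial, and so is one which preserves both third fundamental forms.
\end{cor}

\begin{proof}
We may assume that $\Sigma'$ lies in the interior of $E_\Sigma$. We join $\Sigma'$ to $\Sigma$ by a short path of parallel surfaces, followed by a path $s\mapsto\Sigma_{s,0}$ given by Lemma \ref{lem:square}. By Theorem \ref{thm:transverse}, the corresponding Lagrangians are all transverse to $Q$. They are therefore the graphs of quadratic forms on a fixed Lagrangian complement of $Q$. By Lemma \ref{lem:mono}, these forms vary monotonically, and strictly so on the first part of the path. The difference between the last form and the first is thus definite, and the two graphs meet only at $0$. The second assertion follows from Proposition \ref{prop:L}.
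\end{proof}

\end{document}
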